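\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\sig}{\sigma}
\newcommand{\del}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Pc}{\mathcal{P}}
\DeclareMathOperator{\cls}{cls}
\newcommand{\br}{\vspace{4 mm}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Invariant measures and automatic groups]
{Amenable automatic groups, and a CAT(0) group which is not automatic}
\author{Claude}
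\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the normal forms of an automatic group by means of invariant, and
relatively invariant, measures on its Stone--\v{C}ech compactification.
We prove that (i) every amenable automatic group is virtually abelian, and
(ii) the group of Leary and Minasyan
$$
\langle a,b,t \mid ab=ba,\ ta^2b^{-1}t^{-1}=a^2b,\ tab^2t^{-1}=a^{-1}b^2\rangle
$$
is not automatic. By (i), solvable automatic groups are virtually abelian.
By (ii), a CAT(0) group need not be automatic, and automaticity is not
preserved by quasi-isometries.
\end{abstract}

\subjclass[2020]{20F10, 20F65, 37B05, 43A07}

\maketitle

\tableofcontents

\section*{Introduction}

This paper contains two results on automatic groups. The first,
Theorem \ref{amen}, says that an amenable automatic group is virtually
abelian. For solvable groups this is a conjecture usually attributed to
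Thurston. The second, Theorem \ref{main}, exhibits a group which acts properly
and cocompactly on the product of a Euclidean plane and a tree, and which has
no automatic structure. It gives a negative answer to the question whether all
CAT(0) groups are automatic, and to the question whether automaticity is a
quasi-isometry invariant (Corollary \ref{cor}). For background on these
problems see \cite{E}, \cite{FHT}, \cite{LM} and the survey \cite{Re}.

Our method has parallels with Glasner's analysis of tame minimal systems
\cite{Gl}. When such a system has an invariant measure, he first shows that
the measure is carried by a set whose points can not be brought together. This
produces a tower of isometric and almost one-to-one extensions. He then shows
that a second isometric stage can not occur, because measures would diffuse
along its fibers. For a general acting group the invariant measure is replaced
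by one which is invariant relative to a strongly proximal factor.

We apply measures of these two kinds to the operation of erasing the last letters of a normal
form. No theorem on tame systems is invoked: the finiteness of the automaton
does the work of tameness. For an amenable group we show that, as seen by an
invariant measure, erasure does not merge normal forms. They therefore end in
a succession of periodic stages, and a second argument makes all of these
stages virtually central. For the CAT(0) group we use a measure which is
invariant relative to the boundary of the tree. The contradiction then comes
from diffusion in the circle of rotations of the plane.

\br

A group is {\em automatic} if it has a regular language of normal forms such
that the paths representing $g$ and $gs$, for a generator $s$, stay uniformly
close to each other when traversed at unit speed. It is {\em biautomatic} if
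the analogous condition also holds for left multiplication. Nilpotent
automatic groups were shown to be virtually abelian in \cite[Chapter 8]{E}.
The closest predecessors of Theorem \ref{amen} known to us are the following.

\begin{thm}
A group is virtually abelian if it is
\begin{enumerate}
\item a polycyclic subgroup of a biautomatic group
{\rm (Gersten and Short \cite{GS})};
\item polycyclic and automatic {\rm (Harkins \cite{Ha})}; or
\item solvable and biautomatic {\rm (Roman'kov \cite{Ro})}.
\end{enumerate}
\end{thm}

The group in Theorem \ref{main} is due to Leary and Minasyan, who proved:

\begin{thm}[\cite{LM}]
The group
$$
\langle a,b,t \mid ab=ba,\ ta^2b^{-1}t^{-1}=a^2b,\ tab^2t^{-1}=a^{-1}b^2\rangle
$$
is CAT(0) and is not biautomatic.
\end{thm}

Their proof depends on the two-sided condition, which makes centralizers
quasiconvex, and it leaves automaticity undecided. We are not aware of an
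earlier example of a CAT(0) group which is not automatic.

\br

Several other ingredients have precedents. Cycles of the automaton were used
as directions at infinity by Neumann and Shapiro \cite{NS}, and central loops
appear in Mosher's work \cite{Mo}. The passage from an invariant measure to a
finite orbit is in the spirit of Furstenberg's proof of Borel's density
theorem \cite{F}, which is revisited in the appendix of \cite{Gl}. The measure
of Section \ref{rim-sec} is a variant of Patterson's \cite{Pa}. For hyperbolic
groups, the description of such measures by Markov chains on an automaton is
found in Calegari and Fujiwara \cite{CF}.

\section{A short review of automatic groups}\label{rev-sec}

Let $\Ga$ be a group with a finite symmetric generating set $\Sigma$, and let
$|g|$ be the word length of $g\in\Ga$. For a word $u$ in $\Sigma$ we denote its
length by $\ell(u)$ and the element it represents by $\bar u$. The element
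represented by its first $n$ letters is $u(n)$, with $u(n)=\bar u$ for
$n\ge\ell(u)$. All that we need from the general theory is the next statement;
see \cite[Sections 2.3 and 2.5]{E}.

\begin{thm}\label{std}
If $\Ga$ is automatic then, for a suitable $\Sigma$, there are a constant
$\ka_0$ and a regular language $L$ containing exactly one word $w_g$
representing each $g\in\Ga$, such that
$$
|w_g(n)^{-1}w_{gh}(n)|\le\ka_0|h|
\quad\text{and}\quad
|\ell(w_g)-\ell(w_{gh})|\le\ka_0|h|
$$
for all $g,h\in\Ga$ and $n\ge0$.
\end{thm}

We fix a deterministic finite automaton accepting $L$, and delete the states
which lie on no accepted path. The notations $\bar u$ and $\ell(u)$ will also
be applied to paths in the automaton, and $w_g$ is identified with its path.
By uniqueness of normal forms, {\em distinct paths with the same initial state
and the same final state represent distinct elements}. In particular a
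nonempty loop represents an element of infinite order.

By a {\em component} of a finite directed graph we mean a strongly connected
component containing at least one edge. A path which leaves a component never
returns to it, and an edge belonging to no component is used at most once. A
component is a {\em cycle} if each of its states has just one outgoing edge
within the component. Otherwise it is {\em branching}.

\begin{lem}\label{loops}
Let $q$ be a state in a branching component and $\Ga_0<\Ga$ a subgroup of
finite index. There are two distinct loops $c_1,c_2$ at $q$, of equal length,
with $\bar c_1,\bar c_2\in\Ga_0$.
\end{lem}

\begin{proof}
Follow a fixed path from $q$ to a state with two outgoing edges in the
component, take either edge, and return to $q$. Of the two loops $d_1,d_2$ so
obtained neither is a prefix of the other. Take $c_1=(d_1d_2)^r$ and
$c_2=(d_2d_1)^r$ for a suitable $r\ge1$.
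\end{proof}

\section{On the last letters of a normal form}\label{last-sec}

Let $\beta\Ga$ be the space of ultrafilters on $\Ga$. For $E\subset\Ga$ the
closure $\cls E=\{\om:E\in\om\}$ is clopen. Every map $f$ from $\Ga$ to a
compact Hausdorff space extends continuously by $f(\om)=\lim_{g\to\om}f(g)$.
In particular right translations extend to an action $\om\mapsto\om h$ of
$\Ga$ on $\beta\Ga$. Finitely additive probability measures on $\Ga$
correspond to regular Borel probability measures on $\beta\Ga$ by the rule
$m(E)=m(\cls E)$. Thus $\Ga$ is amenable iff this action has an invariant
probability measure.

Suppose now that $\Ga$ is automatic. For $0\le j\le\ell(w_g)$ let
$\sig_j(g)\in\Ga$ be the element represented by the last $j$ letters of $w_g$.
Since $g\sig_j(g)^{-1}=w_g(\ell(w_g)-j)$, Theorem \ref{std} gives, with
$\ka=2\ka_0$,
\begin{equation}\label{ft}
|\sig_j(g)\,h\,\sig_j(gh)^{-1}|\le\ka|h|
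\end{equation}
whenever $j\le\ell(w_g)$ and $j\le\ell(w_{gh})$.

Let $\om\in\beta\Ga\setminus\Ga$. For each $j$ the last $j$ edges of $w_g$ are
the same for all $g$ in some member of $\om$. In this way $\om$ determines a
left-infinite path $w_\om$ in the automaton, which depends continuously on
$\om$. All but finitely many edges of $w_\om$ lie in one component, the
{\em tail component} of $\om$. The elements $\sig_j(\om)$ are defined for every
$j\ge0$, and (\ref{ft}) holds for all $j$ with $\om$ in place of $g$.

\section{The structure of amenable automatic groups}\label{amen-sec}

In this section $\Ga$ is an amenable automatic group and $m$ is an invariant
probability measure on $\beta\Ga$.

\begin{defn}
A cycle of the automaton is {\em central} if for its simple loop $u$ some
positive power of $\bar u$ has a finite conjugacy class. An edge is
{\em active} if it does not belong to a central cycle.
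\end{defn}

Changing the base state replaces $\bar u$ by a conjugate, so the definition
does not depend on that state. For each central cycle choose such a power, and
let $Z$ be the normal subgroup generated by their conjugacy classes. As $Z$ is
generated by a finite set which is invariant under conjugation, its
centralizer $\Ga_0$ has finite index in $\Ga$. Hence every element of $Z$ has a
finite conjugacy class. It follows that a nonempty loop in a non-central cycle
has infinite order modulo $Z$.

\begin{lem}\label{cosets}
Fix $n$, and let $v$ range over the paths with at most $n$ active edges.
\begin{enumerate}
\item The elements $\bar v$ lie in finitely many cosets of $Z$.
\item For each $c\in\Ga_0$ there are only finitely many elements
$\bar v^{-1}c\bar v$.
\end{enumerate}
\end{lem}

\begin{proof}
1.\ The path $v$ consists of at most $n$ active edges and at most $n+1$ paths
within central cycles. A power of the loop of a central cycle lies in $Z$, so
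each of these pieces has finitely many possible images in $\Ga/Z$.

2.\ As $c$ commutes with $Z$, the element $\bar v^{-1}c\bar v$ depends only on
the coset $Z\bar v$.
\end{proof}

Let $q$ be a state in a component $C$. We denote by $E(q,n)$ the set of those
$g\in\Ga$ for which $w_g$ visits $C$, its last visit is at $q$, and at most $n$
active edges follow this visit. For such $g$ we cut the path at the last visit
and write
$$
w_g=p(g)\,v(g).
$$

\begin{prop}\label{branch}
If $C$ is branching then $m(E(q,n))=0$ for all $q\in C$ and all $n$.
\end{prop}

\begin{proof}
Put $E=E(q,n)$ and let $c_1,c_2$ be as in Lemma \ref{loops}. For $g\in E$,
with $p=p(g)$ and $v=v(g)$, let $\phi_i(g)$ be the element whose normal form is
$pc_iv$. It lies in $E$, with $p(\phi_i(g))=pc_i$ and $v(\phi_i(g))=v$. Thus
$\phi_1$ and $\phi_2$ are injections of $E$ into itself. Their images are
disjoint, because $c_1$ and $c_2$ are distinct and of equal length. Moreover
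$$
\phi_i(g)=g\cdot\bar v^{-1}\bar c_i\bar v .
$$
By Lemma \ref{cosets}.2, $E$ splits into finitely many sets on each of which
$\phi_i$ is a right translation. Therefore $m(\phi_iE)=m(E)$, and
$2m(E)\le m(E)$.
\end{proof}

The next proposition shows that no further periodic stage lies behind the
central ones.

\begin{prop}\label{collapse}
The subgroup $Z$ has finite index in $\Ga$.
\end{prop}

\begin{proof}
Assume that the index is infinite, so that every coset of $Z$ has measure
zero.

\br

1.\ Choose $M\ge1$ such that at each state $q$ of each non-central cycle there
is a loop $u_q$ of length $M$ with $\bar u_q\in\Ga_0$. Let $E(q,n,N)$ consist
of the $g\in E(q,n)$ for which the path $p(g)$ ends with $u_q^N$. Set
$$
Y=\bigcup_{q,n}\ \bigcap_N\ \cls E(q,n,N),
$$
where $q$ runs over the states of the non-central cycles. We claim that
$m(Y)=1$.

For each component, the number of edges of $w_g$ lying in it has a limit in
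$\N\cup\{\infty\}$ as $g\to\om$. By Lemma \ref{cosets}.1, for each $n$ the
elements whose normal forms have at most $n$ active edges form a null set. So
for almost every $\om$ this limit is infinite for some component other than a
central cycle. The sequence of components visited by $w_g$, and the states of
the last visits, are constant on a member of $\om$. Let $C$ be the last
component in this sequence which has an infinite limit and is not a central
cycle. Then $E(q,n)\in\om$ for some $q\in C$ and some $n$. By Proposition
\ref{branch}, for almost every $\om$ the component $C$ is a cycle, and then
$\om\in Y$. This proves the claim.

For $\om\in Y$ the state $q$ is uniquely determined, being the state of the
last visit to the component just described. By Lemma \ref{cosets}.2 the
function
$$
g\mapsto\overline{v(g)}^{\,-1}\,\bar u_q\,\overline{v(g)}
$$
takes finitely many values on $E(q,n)$. Let $z(\om)$ be its limit along $\om$.
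Then $z:Y\to\Ga$ is a Borel map.

\br

2.\ We show that if $\om$ and $\om h$ are both in $Y$, then
\begin{equation}\label{conj}
z(\om h)^r=h^{-1}z(\om)^rh\qquad\text{for some } r\ge1 .
\end{equation}
Let $u,u'$ be the loops of length $M$ associated with $\om,\om h$. There is an
$n$ such that, for every $N$, we can find $g\in\Ga$ with
\begin{gather*}
w_g=p\,u^Nv,\qquad w_{gh}=p'\,u'^{\,N}v',\\
z(\om)=\bar v^{-1}\bar u\bar v,\qquad
z(\om h)=\bar v'^{\,-1}\bar u'\bar v',
\end{gather*}
where $v$ and $v'$ have at most $n$ active edges. Statement (\ref{conj}) is
unchanged when $(\om,h)$ is replaced by $(\om h,h^{-1})$. We may therefore
assume that $\ell(v)\ge\ell(v')$ for infinitely many $N$, and we consider only
these $N$.

Suppose that $0\le i\le N$ and that $j=\ell(v')+iM$ is at most $\ell(v)$. Then
$\sig_j(gh)=\bar u'^{\,i}\bar v'$, while $\sig_j(g)$ is represented by a suffix
of $v$. By (\ref{ft}) and Lemma \ref{cosets}.1, $\bar u'^{\,i}$ lies in a finite
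collection of cosets of $Z$ which does not depend on $N$. Let $D$ be the
number of these cosets. As $\bar u'$ has infinite order modulo $Z$, at most $D$
values of $i$ can occur. Hence for $N\ge D$
$$
0\le\ell(v)-\ell(v')<DM .
$$

Now take $0\le i\le N-D$ and $j=\ell(v)+iM$. Then $\sig_j(g)=\bar u^i\bar v$ and
$\sig_j(gh)=y\bar u'^{\,i}\bar v'$ with $|y|\le DM$. Writing
$f=\bar vh\bar v'^{\,-1}$, we get from (\ref{ft})
$$
|\bar u^if\bar u'^{\,-i}|\le\ka|h|+DM\qquad(0\le i\le N-D).
$$
When $N$ is large two of these elements coincide. Thus $\bar u^rf=f\bar u'^{\,r}$
for some $r\ge1$, which is (\ref{conj}).

\br

3.\ Call $z,z'\in\Ga$ equivalent if $z^r=z'^{\,r}$ for some $r\ge1$. The group
acts by conjugation on the countable set of equivalence classes. By
(\ref{conj}), the image of $m$ under $\om\mapsto[z(\om)]$ is an invariant
probability measure on this set. Let $[z]$, with $z=z(\om)$, be one of its
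atoms. Its orbit is finite, so its stabilizer $\Ga_1$ has finite index in $\Ga$
and is finitely generated. Each generator of $\Ga_1$ commutes with a positive
power of $z$, so one such power commutes with all of $\Ga_1$. This power has a
finite conjugacy class. But $z$ is conjugate to an element $\bar u_q$ coming
from a non-central cycle, a contradiction.
\end{proof}

\begin{thm}\label{amen}
Every amenable automatic group is virtually abelian.
\end{thm}

\begin{proof}
The subgroup $Z\cap\Ga_0$ is abelian, and by Proposition \ref{collapse} it has
finite index.
\end{proof}

\begin{cor}
Every solvable automatic group is virtually abelian.
\end{cor}

\section{A relatively invariant measure}\label{rim-sec}

From here through Section \ref{main-sec}, $\Ga$ is the group of Leary and
Minasyan. We recall its geometry from \cite{LM}. Identify
$A=\langle a,b\rangle$ with the Gaussian integers, so that $a=1$ and
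$b=\mathrm{i}$. Then $\Ga$ is the HNN extension of $A$ in which $t$ conjugates
$(2-\mathrm{i})A$ onto $(2+\mathrm{i})A$ by multiplication with
$$
\zeta=\frac{2+\mathrm{i}}{2-\mathrm{i}}=\frac{3+4\mathrm{i}}5 .
$$
This number has modulus one. It is not an algebraic integer, hence not a root
of unity.

Let $A$ act on $\Cx$ by translations and let $t$ act by multiplication with
$\zeta$. This defines an isometric action
$$
g\cdot z=\zeta^{\tau(g)}z+x(g),
$$
where $\tau:\Ga\to\Z$ is the exponent sum of $t$. The group also acts, without
inversions, on its Bass--Serre tree $T$. This tree is $10$-regular, the action
is transitive on vertices, and $A$ is the stabilizer of a vertex $o$. Since
$A$ acts on $\Cx$ as a lattice, the diagonal action on the CAT(0) space
$\Cx\times T$ is proper and cocompact.

Put $\|g\|=d(o,go)$, and note that $|\tau(g)-\tau(g')|\le d(go,g'o)$. The map
$x$ sends each coset $gA$ bijectively onto an isometric copy of the Gaussian
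integers. Therefore, uniformly over the vertices $v$ of $T$,
\begin{equation}\label{count}
\#\{g: go=v,\ |x(g)|\le n\}=\pi n^2+O(n).
\end{equation}

For an end $\xi\in\partial T$ let
$b_\xi(v)=\lim_{v'\to\xi}\,(d(v,v')-d(o,v'))$ be its Busemann function. The set
$$
\Om=\{\om\in\beta\Ga:\lim_{g\to\om}\|g\|=\infty\}
$$
is closed and invariant. It is mapped continuously to the strongly proximal
system $\partial T$ by
$$
\xi(\om)=\lim_{g\to\om}g^{-1}o,\qquad\text{and}\qquad\xi(\om h)=h^{-1}\xi(\om).
$$
The following measure is invariant relative to $\partial T$, in the sense that
its Radon--Nikod\'ym derivatives depend only on $\xi(\om)$.

\begin{lem}\label{rim}
There is a regular Borel probability measure $m$ on $\Om$ such that:
\begin{enumerate}
\item For every Borel set $E\subset\Om$ and every $h\in\Ga$,
$$
m(Eh)=\int_E9^{-b_{\xi(\om)}(ho)}\,dm(\om).
$$
In particular $m$ is $A$-invariant.
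\item For each $r$, the $r$-th vertex of the ray from $o$ to $\xi(\om)$ is
uniformly distributed on the sphere of radius $r$ about $o$.
\end{enumerate}
\end{lem}

\begin{proof}
Give $g\in\Ga$ the weight $9^{-\|g\|}$ and let
$$
F_n=\{g:\|g\|\le n,\ |x(g)|\le n\}.
$$
The sphere of radius $r\ge1$ in $T$ has $10\cdot9^{r-1}$ vertices, so by
(\ref{count}) the weight of $F_n$ is $\frac{10}9\pi n^3+O(n^2)$. Let $m_n$ be
the normalized weight on $F_n$, and let $m$ be a weak$^*$ limit point of the
$m_n$ on $\beta\Ga$. For fixed $r$ we have $m_n\{g:\|g\|\le r\}=O(1/n)$, so $m$
is carried by $\Om$.

1.\ Given $h$ there is a $c$ with $F_{n-c}\subset F_nh\subset F_{n+c}$ for all
large $n$, and $F_{n+c}\setminus F_{n-c}$ has weight $O(n^2)$. Passing from $g$
to $gh$ multiplies the weight by $9^{-(\|gh\|-\|g\|)}$. The bounded function
$$
\|gh\|-\|g\|=d(ho,g^{-1}o)-d(o,g^{-1}o)
$$
tends to $b_{\xi(\om)}(ho)$ as $g\to\om\in\Om$. This proves the formula for
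clopen sets, and regularity gives it for Borel sets.

2.\ As $|x(g^{-1})|=|x(g)|$ and $\|g^{-1}\|=\|g\|$, each $m_n$ is invariant
under inversion. So by (\ref{count}) the $m_n$-distribution of $g^{-1}o$ is
uniform on each sphere, up to a factor $1+O(1/n)$. The assertion follows in
the limit.
\end{proof}

The integers $0,\dots,4$ represent the residue classes modulo $2+\mathrm{i}$,
and also modulo $2-\mathrm{i}$. Hence the symmetric set
$$
K=\{(a^jta^j)^{\pm1}:0\le j\le4\}
$$
is mapped bijectively onto the neighbors of $o$ by $k\mapsto ko$. The vertices
of the ray from $o$ to $\xi(\om)$ are therefore $k_1k_2\cdots k_no$, for a
unique sequence $k_n=k_n(\om)\in K$ with $k_{n+1}\ne k_n^{-1}$. Define
$$
P\om=\om k_1(\om),\qquad\tau_n(\om)=\tau(k_1\cdots k_n).
$$
Then $P^n\om=\om k_1\cdots k_n$.

\begin{lem}\label{parent}
\begin{enumerate}
\item The map $P:\Om\to\Om$ preserves $m$.
\item For every $D$ we have $m\{|\tau_n|\le D\}\to0$ as $n\to\infty$.
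\end{enumerate}
\end{lem}

\begin{proof}
1.\ The ten sets $\Om_k=\{\om:k_1(\om)=k\}$ partition $\Om$. Translation by $k$
maps $\Om_k$ onto $\Om\setminus\Om_{k^{-1}}$. On $\Om_k$ we have
$b_{\xi(\om)}(ko)=-1$, so this translation multiplies the measure by $9$. Thus
$$
m(P^{-1}E)=\frac19\sum_{k\in K}m(E\setminus\Om_{k^{-1}})=m(E).
$$

2.\ By Lemma \ref{rim}.2, given $k_1,\dots,k_n$ the element $k_{n+1}$ is
uniformly distributed on $K\setminus\{k_n^{-1}\}$. So the signs
$\tau(k_n)=\pm1$ form a symmetric Markov chain which changes its state with
probability $4/9$. By the central limit theorem for this chain,
$\tau_n/\sqrt n$ has a nondegenerate Gaussian limit.
\end{proof}

\section{Some properties of typical normal forms}\label{typ-sec}

In this section and the next we assume, aiming at a contradiction, that $\Ga$
is automatic. We use the notation of Sections \ref{rev-sec} and \ref{last-sec}.

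\begin{defn}
A component $C$ of the automaton is {\em escaping} if for each $D$ only
finitely many paths $u$ in $C$ satisfy $\|\bar u\|\le D$. It is {\em elliptic}
if it is a cycle whose simple loop represents an element fixing a vertex of $T$.
\end{defn}

\begin{lem}\label{esc}
Every component is either escaping or elliptic.
\end{lem}

\begin{proof}
An element of $\Ga$ which fixes no vertex translates along an axis in $T$. This
settles the case of a cycle.

Let $C$ be branching, and suppose it is not escaping. Fix $q\in C$. Extending
paths at both ends by paths of bounded length, we get an infinite set $U$ of
loops at $q$ on which $\|\bar u\|$ is bounded. Let $c_1,c_2$ be distinct loops
at $q$ of equal length, and pick $u_1\in U$. No word begins with both $u_1c_1$
and $u_1c_2$. So for one of these two loops, call it $d_1$, infinitely many
members of $U$ are longer than $d_1$ and do not begin with it. Keep only these
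members and repeat. We obtain loops $d_1,d_2,\dots$ at $q$, none a prefix of
another, and an integer $D$ with $\|\bar d_i\|\le D$ for all $i$.

Fix $M>9^D$. The $M^r$ products of $r$ loops taken from $d_1,\dots,d_M$ are
distinct loops at $q$, so they represent distinct elements $g$. These satisfy
$\|g\|\le Dr$ and $|x(g)|=O(r)$. By (\ref{count}) there are only
$O(9^{Dr}r^2)$ such elements, which is absurd for large $r$.
\end{proof}

Let $y=\cdots e_2e_1$ be a left-infinite path, all but finitely many of whose
edges lie in an escaping component. The vertices
$(\bar e_j\cdots\bar e_1)^{-1}o$ move by bounded steps and their distance from
$o$ tends to infinity. So they converge to an end $\eta(y)\in\partial T$.
Clearly $\eta(yu)=\bar u^{-1}\eta(y)$ when $u$ is a finite path continuing $y$.

\begin{lem}\label{local}
Let $C$ be escaping and let $h\in\Ga$. There is an $N$ such that, for
left-infinite paths $y$ lying in $C$, the number $b_{\eta(y)}(ho)$ depends
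only on the last $N$ edges of $y$.
\end{lem}

\begin{proof}
Let $c=\max_{s\in\Sigma}\|s\|$, and choose $N$ so that $\|\bar u\|>\|h\|+c$ for
all paths $u$ in $C$ of length at least $N$. Then the vertices
$(\bar e_j\cdots\bar e_1)^{-1}o$ with $j\ge N$ lie in a single connected
component of the complement of the closed ball of radius $\|h\|$ about $o$.
This connected component is determined by the last $N$ edges, and it
determines $b_{\eta(y)}(ho)$.
\end{proof}

\begin{prop}\label{typical}
There is an invariant Borel set $\Om_0\subset\Om$ of measure one such that for
every $\om\in\Om_0$ the tail component is escaping and $\eta(w_\om)=\xi(\om)$.
\end{prop}

\begin{proof}
By (\ref{ft}), for fixed $\om$ and $h$ the two sequences
\begin{equation}\label{two}
\sig_j(\om)^{-1}\qquad\text{and}\qquad h\,\sig_j(\om h)^{-1}
\end{equation}
stay at bounded distance in $\Ga$. The same is then true of their images in
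$T$ and in $\Cx$.

\br

1.\ Let $E$ be the set of $\om\in\Om$ with an elliptic tail component. By Lemma
\ref{esc} this is the set where the sequence $\sig_j(\om)^{-1}o$ is bounded, so
$E$ is invariant. For $\om\in E$ write $w_\om=\cdots uuuv$, with $u$ a simple
loop. The element $\bar u$ is conjugate to a nontrivial element of $A$, so it
acts on $\Cx$ as a nonzero translation. Consequently
$$
V(\om):=\lim_{j\to\infty}\frac{x(\sig_j(\om)^{-1})}j
=-\zeta^{-\tau(\bar v)}\,\frac{x(\bar u)}{\ell(u)}
$$
is nonzero and takes only countably many values. From (\ref{two}) we get
$V(\om h)=\zeta^{-\tau(h)}V(\om)$, and hence $V\circ P^n=\zeta^{-\tau_n}V$.

Suppose $m(E)>0$. Choose a finite set $F\subset\Cx\setminus\{0\}$ with
$m\{V\in F\}>\frac34m(E)$. As $P$ preserves $m$, for every $n$ both $V$ and
$V\circ P^n$ lie in $F$ on a set of measure at least $\frac12m(E)$. On this set
$\zeta^{\tau_n}\in FF^{-1}$. Since $\zeta$ is not a root of unity, this bounds
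$|\tau_n|$ independently of $n$, contrary to Lemma \ref{parent}.2. Thus
$m(E)=0$.

\br

2.\ On $\Om\setminus E$ the end $\eta(w_\om)$ is defined, and (\ref{two}) gives
$\eta(w_{\om h})=h^{-1}\eta(w_\om)$. So the set $E'\subset\Om\setminus E$ on
which $\eta(w_\om)\ne\xi(\om)$ is invariant. For $\om\in E'$ let $r(\om)$ be the
distance from $o$ to the line joining these two ends. Then
$r(P\om)=\max\{r(\om)-1,0\}$, and therefore
$$
m\{r\ge1\}=m\{r\circ P^n\ge1\}=m\{r\ge n+1\}\to0 .
$$
Thus $\{r\ge1\}$ is a null set. Since $\Ga$ is transitive on the vertices of
$T$, the countably many translates of this set cover $E'$. They are null by
Lemma \ref{rim}.1, so $m(E')=0$. Take $\Om_0=\Om\setminus(E\cup E')$.
\end{proof}

\section{A proposition on the diffusion of rotations}\label{diff-sec}

We now follow the normal forms of $g$ and $ga$ together. Define a finite
directed graph $\Pc$ as follows. Its vertices are the triples $(q,q',\del)$,
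where $q,q'$ are states and $\del\in\Ga$ satisfies $|\del|\le\ka|a|$. A pair of
edges of the automaton, from $q$ to $r$ with label $s$ and from $q'$ to $r'$
with label $s'$, gives an edge
$$
(q,q',\del)\longrightarrow(r,r',s^{-1}\del s')
$$
whenever both triples are vertices. A vertex $(q,q',\del)$ is {\em terminal} if
$q$ and $q'$ are accepting and $\del=a$. For paths in $\Pc$, the notations
$\bar u$ and $\eta(y)$ refer to the first coordinate.

For $\om\in\Om$ put
$$
\del_j(\om)=\sig_j(\om)\,a\,\sig_j(\om a)^{-1}.
$$
By (\ref{ft}), the paths $w_\om$ and $w_{\om a}$, aligned at their right ends,
together with the elements $\del_j(\om)$ form a left-infinite path $W_\om$ in
$\Pc$ which ends at a terminal vertex. Let $v_j(\om)$ be the vertex of $W_\om$
which lies $j$ steps before the end. Its third coordinate is $\del_j(\om)$.

Let $\Cc$ be a component of $\Pc$, and $u$ a finite path from a vertex of
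$\Cc$ to a terminal vertex. Set
$$
\Om(\Cc,u)=\{\om\in\Om_0: W_\om=yu\text{ for a left-infinite path $y$ in }\Cc\}.
$$
If this set is nonempty, then the first coordinates of $\Cc$ lie in an
escaping component of the automaton. In that case Lemma \ref{local} applies to
paths in $\Cc$.

\begin{lem}\label{conf}
Suppose that some set $\Om(\Cc,u)$ is nonempty. There is a finite Borel
measure $\nu$ on the space of left-infinite paths in $\Cc$ such that:
\begin{enumerate}
\item For every $u$ as above, the image of $m|_{\Om(\Cc,u)}$ under
$\om\mapsto y$ is the measure $9^{-b_{\eta(y)}(\bar uo)}\,d\nu(y)$, restricted
to the paths which end at the initial vertex of $u$.
\item If $e$ is an edge of $\Cc$, and $E$ is a Borel set of paths ending at the
initial vertex of $e$, then
$$
\nu(Ee)=\int_E9^{-b_{\eta(y)}(\bar eo)}\,d\nu(y).
$$
\end{enumerate}
\end{lem}

\begin{proof}
1.\ Let $u$ and $u'$ lead from the same vertex $(q,q',\del)$ of $\Cc$ to
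terminal vertices, and put $h=\bar u^{-1}\bar u'$. Suppose that the pair
$(w_g,w_{ga})$ ends with $u$. Removing $u$ leaves prefixes $p,p'$ which lead to
$q,q'$ and satisfy $\bar p^{-1}\bar p'=\del$. Appending the two coordinates of
$u'$ to them gives two accepted words. The first represents $gh$ and, since
$u'$ ends at a terminal vertex, the second represents $gha$. By uniqueness
they are $w_{gh}$ and $w_{gha}$.

Passing to ultrafilters, and using the invariance of $\Om_0$, we see that
translation by $h$ maps $\Om(\Cc,u)$ onto $\Om(\Cc,u')$ and replaces $yu$ by
$yu'$. For $\om\in\Om(\Cc,u)$ Proposition \ref{typical} gives
$\xi(\om)=\bar u^{-1}\eta(y)$, so that
$$
b_{\xi(\om)}(ho)=b_{\eta(y)}(\bar u'o)-b_{\eta(y)}(\bar uo).
$$
Let $\nu_u$ denote the image of $m|_{\Om(\Cc,u)}$ under $\om\mapsto y$. By Lemma
\ref{rim}.1, the finite measure $9^{b_{\eta(y)}(\bar uo)}\,d\nu_u(y)$ depends
only on the initial vertex of $u$. Every vertex of $\Cc$ is the initial vertex
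of some $u$. Let $\nu$ be the sum of these measures over the vertices of $\Cc$.

2.\ Let $u$ lead from the end of $e$ to a terminal vertex. By definition,
$y\mapsto ye$ carries $\nu_{eu}$ to the restriction of $\nu_u$ to the paths
ending with $e$. The formula follows from part 1 and the identity
$b_{\eta(ye)}(\bar uo)=b_{\eta(y)}(\bar e\bar uo)-b_{\eta(y)}(\bar eo)$.
\end{proof}

The next proposition says that, on average, the rotation accumulated along a
normal form is uncorrelated with the position in the graph $\Pc$.

\begin{prop}\label{diff}
For every complex function $F$ on the vertices of $\Pc$,
$$
\lim_{n\to\infty}\frac1n\sum_{j=1}^n
\int_\Om\zeta^{-\tau(\sig_j(\om))}F(v_j(\om))\,dm(\om)=0 .
$$
\end{prop}

\begin{proof}
The sets $\Om(\Cc,u)$, where the (possibly empty) path $u$ does not begin with
an edge of $\Cc$, form a countable partition of $\Om_0$. The integrands are
uniformly bounded. It is therefore enough to prove the assertion with $\Om$
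replaced by one such set of positive measure. Let $\nu\ne0$ be given by Lemma
\ref{conf}, and rescale it to be a probability measure.

\br

1.\ We first show that $\nu$ is a Markov measure. By Lemma \ref{local} there is
an $N\ge1$ such that, for all edges $e$ of $\Cc$, the number
$9^{-b_{\eta(y)}(\bar eo)}$ depends only on $e$ and on the path $B$ formed by
the last $N$ edges of $y$. Denote it by $\lambda(B,e)$. Call the paths of
length $N$ in $\Cc$ {\em blocks}. For $y=\cdots e_2e_1$ let
$$
B_i=e_{i+N}\cdots e_{i+1}\qquad(i\ge0).
$$
Write $[c]$ for the set of left-infinite paths in $\Cc$ which end with the
finite path $c$. Lemma \ref{conf}.2 gives
\begin{equation}\label{cyl}
\nu[e_{i+N}\cdots e_1]=\nu[B_i]\prod_{r=1}^i\lambda(B_r,e_r).
\end{equation}
Some block has positive measure, and it can be continued in $\Cc$ to a path
ending with any prescribed block. So by (\ref{cyl}) every block has positive
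measure. Formula (\ref{cyl}) now shows that $B_0,B_1,\dots$ is a homogeneous
Markov chain. A transition from $B$ to $B'$ is possible exactly when
$B'e=e'B$ for some edge $e'$, where $e=e(B)$ is the last edge of $B$. Its
probability is then
$$
p(B,B')=\nu[B']\,\lambda(B',e)/\nu[B]>0 .
$$
The chain is irreducible because $\Cc$ is strongly connected.

\br

2.\ Consider the matrix
$$
Q(B,B')=\zeta^{-\tau(\overline{e(B)})}\,p(B,B').
$$
We claim that $1$ is not an eigenvalue of $Q$. Suppose that $Qf=f\ne0$. At a
block $B$ where $|f|$ is maximal, $f(B)$ is a convex combination of numbers of
modulus at most $|f(B)|$. Hence
$$
f(B')=\zeta^{\tau(\overline{e(B)})}f(B)\qquad\text{whenever } p(B,B')>0 .
$$
By irreducibility $|f|$ is constant and this relation holds at every block.
Thus for every left-infinite path in $\Cc$ and every $i$,
$$
\zeta^{\tau(\bar e_i\cdots\bar e_1)}=f(B_i)/f(B_0).
$$
The right side takes finitely many values and $\zeta$ is not a root of unity.
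So for each $\om\in\Om(\Cc,u)$ the sequence $\tau(\sig_j(\om))$ is bounded.

Now the vertices $\sig_j(\om)^{-1}o$ go from $o$ to $\xi(\om)$ by bounded steps.
They therefore pass within a bounded distance of every vertex of the ray from
$o$ to $\xi(\om)$. It follows that $\sup_n|\tau_n(\om)|<\infty$ on $\Om(\Cc,u)$.
By Lemma \ref{parent}.2 this set is null, contrary to its choice. The claim is
proved.

\br

3.\ The powers of $Q$ are bounded, so by the claim
\begin{equation}\label{ces}
\frac1n\sum_{i=0}^{n-1}Q^i=\frac1n(I-Q^n)(I-Q)^{-1}\longrightarrow0 .
\end{equation}
By Lemma \ref{local} there is an $i_0$ such that the density
$\rho(y)=9^{-b_{\eta(y)}(\bar uo)}$ is a function of $B_0,\dots,B_{i_0}$. Let
$\hat F(B)$ be the value of $F$ at the final vertex of $B$. Take $i\ge i_0$ and
$j=i+\ell(u)$. By Lemma \ref{conf}.1 and the Markov property, the integral of
$\zeta^{-\tau(\sig_j)}F(v_j)$ over $\Om(\Cc,u)$ equals, up to a factor
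independent of $j$,
$$
\int\rho\,\zeta^{-\tau(\bar e_i\cdots\bar e_1)}\hat F(B_i)\,d\nu
=\int\rho\,\zeta^{-\tau(\bar e_{i_0}\cdots\bar e_1)}\,
(Q^{i-i_0}\hat F)(B_{i_0})\,d\nu .
$$
By (\ref{ces}) the Ces\`aro means of these numbers tend to zero.
\end{proof}

\section{A CAT(0) group which is not automatic}\label{main-sec}

It remains to confront Proposition \ref{diff} with the invariance of $m$
under $A$.

\begin{thm}\label{main}
The group
$$
\Ga=\langle a,b,t \mid ab=ba,\ ta^2b^{-1}t^{-1}=a^2b,\
tab^2t^{-1}=a^{-1}b^2\rangle
$$
is not automatic.
\end{thm}

\begin{proof}
Suppose it is. For each $j$ the function $f_j(\om)=x(\sig_j(\om)^{-1})$ is
continuous on $\Om$. Apply both sides of the identity
$$
\sig_j(\om)^{-1}\del_j(\om)=a\,\sig_j(\om a)^{-1}
$$
to the point $0\in\Cx$. As $a$ acts by $z\mapsto z+1$, we obtain
\begin{equation}\label{offset}
\zeta^{-\tau(\sig_j(\om))}\,x(\del_j(\om))=1+f_j(\om a)-f_j(\om).
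\end{equation}
The measure $m$ is $a$-invariant, so for every $j$
$$
\int_\Om\zeta^{-\tau(\sig_j(\om))}\,x(\del_j(\om))\,dm(\om)=1 .
$$
This contradicts Proposition \ref{diff} for the function
$F(q,q',\del)=x(\del)$.
\end{proof}

\begin{cor}\label{cor}
\begin{enumerate}
\item There is a group which acts properly and cocompactly by isometries on a
three-dimensional CAT(0) space and is not automatic.
\item A group which is quasi-isometric to an automatic group need not be
automatic.
\end{enumerate}
\end{cor}

\begin{proof}
The group $\Ga$ acts properly and cocompactly on $\Cx\times T$. So does the
product $\Z^2\times\mathbb{F}_5$ of $\Z^2$ with the free group of rank five,
and hence the two groups are quasi-isometric. The latter is a direct product
of automatic groups, so it is automatic \cite[Section 4.1]{E}.
\end{proof}

In Proposition \ref{branch} the measure had to be invariant under translations
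coming from loops of the automaton. A measure which is only invariant under a
subgroup need not have this property, and we do not know the answer to the
following.

\begin{prob}
Is every finitely generated amenable subgroup of an automatic group virtually
abelian?
\end{prob}

\section{Examples}

The following examples show where the various steps are needed.

\begin{itemize}
\item
Let $\Ga=\langle z,s\mid s^2=1,\ szs=z^{-1}\rangle$, with normal forms $z^n$
and $sz^n$. All cycles are central and we may take $Z=\Ga_0=\langle z\rangle$,
although the center of $\Ga$ is trivial. The conjugates $z^{-n}sz^n$ are
distinct, so the restriction $c\in\Ga_0$ in Lemma \ref{cosets}.2 is necessary.

\item
The solvable group $\langle a,t\mid tat^{-1}=a^2\rangle$ is asynchronously
automatic \cite[Section 7.4]{E} and is not virtually abelian. So Theorem
\ref{amen} fails if the normal forms of $g$ and $gs$ may be traversed at
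different speeds.

\item
The group $\Z^2\times\mathbb{F}_5$ acts on $\Cx\times T$ without rotating the
plane, and it has two obvious automatic structures. If the $\Z^2$ coordinate
is written last, the typical tail component is elliptic. For the group of
Leary and Minasyan this behavior is excluded by Proposition \ref{typical}. If
the $\Z^2$ coordinate is written first, the typical tail component is escaping
and both sides of (\ref{offset}) are identically $1$. This is the behavior
excluded by Proposition \ref{diff}.
\end{itemize}

\end{document}
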